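\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\DeclareMathOperator{\crs}{cr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}

\title{Curves intersecting at most $k$ times: the sharp growth rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on an orientable surface of Euler characteristic $\chi<0$, a set of non-isotopic essential simple closed curves that pairwise intersect at most $k\ge1$ times has at most $k(15|\chi|+2)^{k+1}$ elements. This proves Greene's conjecture for every $k$; the case $k=1$ is due to Aougab and Gaster. For each $k$ we also determine the order of the maximum uniformly in the genus $g$ and the number $n$ of punctures, and its exact leading term when $n/(g+1)\to\infty$.
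\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected surface of finite type with Euler characteristic $\chi<0$. A simple closed curve on $S$ is \emph{essential} if it does not bound a disc, a once-punctured disc or a M\"obius band. A \emph{$k$-system} is a set of pairwise non-isotopic essential simple closed curves, any two of which have geometric intersection number $\iota\le k$. Let $N_k(S)$ be the largest size of a $k$-system. We write $S_{g,n}$ for the orientable surface of genus $g$ with $n$ punctures, and $S_g=S_{g,0}$. Constants in $O_k$ and $\Theta_k$ depend only on $k$.

\subsection*{Previous results}
Juvan, Malni\v c and Mohar \cite{JMM} proved that $N_k(S)$ is finite. Przytycki \cite{P} showed that the analogous maximum for arcs is $\Theta_k(|\chi|^{k+1})$. He deduced a polynomial bound for curves, which Aougab, Biringer and Gaster \cite{ABG} improved. For fixed $k$, the best results known to us are the following.

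\begin{itemize}
\item Greene \cite{G1,G2} proved that $c_k\,g^{k+1}\le N_k(S_g)\le C_k\,g^{k+1}\log g$. He conjectured that $N_k(S_g)=\Theta_k(g^{k+1})$ \cite[Conjecture 1]{G2}.
\item Aougab and Gaster \cite{AG} settled the case $k=1$, proving $N_1(S)\le 2016|\chi|^2+338|\chi|$ for orientable $S$. They expect their method to extend to larger $k$ and leave this to later work.
\item For fixed $g$, the number $N_1(S_{g,n})$ grows linearly in $n$, by Malestein, Rivin and Theran \cite{MRT}. Also $N_2(S_{g,n})=\Theta(n^3)$ for fixed $g$, by \cite{ABG}. Greene \cite[\S2]{G2} asked for the size of $N_3(S_{1,n})$, which he placed between the orders $n^3$ and $n^4\log n$.
\end{itemize}

\subsection*{New results}

\begin{mainthm}\label{A}
Let $k\ge1$. If $S$ is orientable, then
\[
N_k(S)\le k\,(15|\chi|+2)^{k+1}\qquad\text{and}\qquad N_1(S)\le(9|\chi|+8)^2 .
\]
If $S$ is non-orientable, then $N_k(S)\le k\,(24|\chi|+2)^{k+1}$.
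\end{mainthm}

In particular $N_k(S_g)\le k(30g)^{k+1}$, so Greene's conjecture holds for every $k$. For $k=1$ the leading constant drops from $2016$ to $81$. Our second result separates the roles of the genus and the punctures.

\begin{mainthm}\label{B}
Let $k\ge 1$ and $2g-2+n>0$. Then
\[
N_k(S_{g,n})=
\begin{cases}
\dbinom{n}{k+1}+O_k\big((g+1)(g+n)^{k}\big) & \text{if $k$ is even},\\[3mm]
(2g+1)\dbinom{n}{k}+O_k\big((g+1)^2(g+n)^{k-1}\big) & \text{if $k$ is odd}.
\end{cases}
\]
Moreover, uniformly over all $(g,n)\neq(0,3)$,
\[
N_k(S_{g,n})=\Theta_k\big(|\chi|^{k+1}\big)\ \text{ for even $k$},\qquad
N_k(S_{g,n})=\Theta_k\big((g+1)|\chi|^{k}\big)\ \text{ for odd $k$}.
\]
\end{mainthm}

For example $N_3(S_{1,n})=\frac12n^3+O(n^2)$, which answers Greene's question. The new cases of Theorem \ref{B} are those with $k\ge2$.

\subsection*{Method and credits}
For Theorem \ref{A} we write curves as periodic words in a trivalent graph and charge each curve to a maximal word after which two curves diverge. Stopping such words at the point of divergence lowers their crossing numbers by one, and this step can be repeated. The step is a combinatorial form of Przytycki's passage from arcs to slits \cite{P}. The use of a maximal multicurve and of a prefix-free family is inspired by \cite{AG}, and punctures are placed on curves of the system in \cite{ABG,G1}. The words we count are variants of the special factors of combinatorics on words \cite{C}. The main difficulty is that a word longer than its curve may count one crossing several times. Lemma \ref{forks} lets us use only short words.

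For Theorem \ref{B} we fill in punctures one at a time, as in \cite{MRT,ABG}, guided by the description of the fibres of this operation in \cite{KLS}. We show that the curves lost in one step are counted by a $(k-1)$-system on the surface in which the puncture is replaced by a crosscap. This gives a recursion of Sauer--Shelah type, and it is the reason that Theorem \ref{A} includes non-orientable surfaces.

\subsection*{Standard facts}
We use the following facts, which do not require orientability; see \cite{E,HS}, and \cite[Chapter 1]{FM} for the orientable case.
\begin{itemize}
\item Essential simple closed curves represent primitive conjugacy classes.
\item Homotopic non-trivial simple closed curves are isotopic, and they cobound an annulus if they are disjoint.
\item Two transverse non-trivial simple closed curves are in minimal position if and only if no complementary region is a bigon. Distinct simple closed geodesics are in minimal position.
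\end{itemize}
We also have $N_0(S)\le3|\chi|$, since cutting along a $0$-system gives pieces $Y$ with $\chi(Y)<0$ and at most $|\chi(Y)|+2\le3|\chi(Y)|$ boundary circles each. In the orientable case, $N_0(S_{g,n})=3g-3+n\le\frac32|\chi|$.

\section{Words and crossings}\label{words}

Let $G$ be the trivalent graph dual to an ideal triangulation of a punctured surface $S'$. It is a spine of $S'$ with
\[
M=6|\chi(S')|
\]
directed edges. Its universal cover is a tree $T$ embedded in the plane, and $\pi=\pi_1(S')$ acts on $T$ without fixing any point. Orient the plane.

\subsection*{Exits and words}
A directed edge $e$ of $T$ can be continued without backtracking by a left edge or a right edge. Give $e$ an interval $I_e=[-1,1]$ of \emph{exits}. The exit $-1$ is the left edge and $+1$ is the right edge. The other exits are formal symbols called \emph{pins}; think of them as stopping places between the two edges. An element $h\in\pi$ maps $I_e$ to $I_{he}$ by $s\mapsto\pm s$, according as $h$ preserves or reverses orientation. So each directed edge of $G$ also has an interval of exits. We order it by fixing a lift of that directed edge, which we denote by the same letter.

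A \emph{word} in $G$ or $T$ is a finite non-backtracking edge path with at least one edge, optionally with a pin at either end or both. A terminal pin lies in $I_e$, where $e$ is the last edge. An initial pin is a terminal pin of the reversed word. The \emph{length} $|w|$ is the number of edges. If $w$ ends with $e$ and has no terminal pin, and $s\in I_e$, then $ws$ is the word obtained by appending the edge or pin $s$.

Suppose a word $X$ in $T$ contains the edge $e$, in either direction. Following $X$ in the direction of $e$, immediately after $e$ we meet another edge, a pin, or an unpinned end. In the first two cases this element of $I_e$ is the \emph{exit of $X$ at $e$}.

\subsection*{Crossings}
Let $X,Y$ be words in $T$ with a common edge. Their paths intersect in a segment $\sigma$. Choose a direction on $\sigma$, and take left and right facing in this direction. We say that $X$ and $Y$ \emph{split} at an end of $\sigma$ if both have an exit there and the two exits differ. Write $X<_+Y$ if they split at the front end with $X$ on the left. Write $X<_-Y$ if they split at the rear end with $X$ on the left. The words \emph{cross} if
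\[
(X<_-Y\text{ and }Y<_+X)\qquad\text{or}\qquad(Y<_-X\text{ and }X<_+Y).
\]
Words without a common edge do not cross. Crossing is independent of the direction of $\sigma$ and is $\pi$-invariant. We use two elementary observations.

\begin{itemize}
\item A crossing depends only on $\sigma$ and the four exits at its ends. Hence it persists when the words are extended.
\item For words containing a fixed directed edge $e$, with common segments directed like $e$, the relation $<_-$ is transitive. Indeed, it compares the sequences of exits read backwards from $e$ at their first difference.
\end{itemize}

For words $x,y$ in $G$ with lifts $X,Y$, put
\[
\crs(x,y)=\#\{h\in\pi: X\text{ crosses }hY\}.
\]
This number is symmetric, is unchanged by reversing a word, and does not decrease when a word is extended. Call $x$ \emph{simple} if $\crs(x,x)=0$.

\begin{lem}\label{between}
Let $a<b$ be exits such that $wa$ and $wb$ are simple. Then $\crs(ws,wt)=0$ for all $s,t\in[a,b]$.
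\end{lem}

\begin{proof}
Let $W$ be the lift of $w$ ending with the fixed lift of its last edge. Suppose that $Ws$ crosses $h(Wt)$ along $\sigma$. Then $h\ne1$, because $Ws$ and $Wt$ do not split at the initial end of $W$. If $s$ is an edge, it does not lie in $\sigma$, since otherwise $\sigma$ would reach an unpinned end. The same holds for $ht$. So $\sigma=W\cap hW$.

Suppose that $\sigma$ contains the last edges of both $W$ and $hW$. Then $\sigma$ is a terminal segment of both, so $h\sigma=\sigma$. Thus $h$ fixes the midpoint of $\sigma$, which is impossible. By symmetry we may therefore assume that $\sigma$ omits the last edge of $hW$. Then $Ws$ crosses $hW$.

If $\sigma$ also omits the last edge of $W$, then $W$ crosses $hW$. Otherwise $hW$ has an exit $r\ne s$ at that edge. The crossing then persists when we replace $s$ by $b$ (if $r<s$) or by $a$ (if $r>s$). In every case $Wa$ or $Wb$ crosses $hW$, and hence crosses its own translate by $h$. This contradicts simplicity.
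\end{proof}

\begin{lem}\label{drop}
Let $u,v$ be words in $G$ that end with the same directed edge $e$ and have no terminal pins. Suppose that their lifts $U,V$ ending with $e$ satisfy $U<_-V$. Let $a<c<b$ and $a'<c<b'$ in $I_e$, and suppose that $ua,ub,va',vb'$ are simple. Then
\[
\crs(uc,vc)\le\crs(ub,va')-1 .
\]
\end{lem}

\begin{proof}
First, \emph{a translate $Y$ of $Vc$ that crosses $Uc$ also crosses $Ub$.} This is clear if $Y$ does not contain $e$. Otherwise $Y$ has an exit $r\neq c$ at $e$. If $r<c$, then $r<b$ and the crossing persists. If $r>c$, then $Uc<_+Y$, so $Y<_-U<_-V$. Also $Va'<_+Y$, because $a'<r$. So $Y$ crosses $Va'$, contrary to Lemma \ref{between}.

Second, \emph{a translate $Y$ of $Ub$ that crosses $Vc$ also crosses $Va'$.} Again we may assume that $Y$ contains $e$ and has an exit $r\ne c$ there. If $r>c$, the crossing persists. If $r<c$, then $Y<_+Vc$, so $U<_-V<_-Y$. Also $Y<_+Ub$. So $Y$ crosses $Ub$, contrary to the simplicity of $ub$.

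Together these show that if $Uc$ crosses $h(Vc)$, then $Ub$ crosses $h(Va')$. For $h=1$, the words $Uc$ and $Vc$ do not cross, since they have the same exit at $e$. But $Ub$ and $Va'$ do cross, since $U<_-V$ and $a'<b$.
\end{proof}

For $j\ge-1$, a \emph{$j$-fan} is a finite set $F$ of simple words in $G$ such that:
\begin{enumerate}
\item all members start with the same pin and the same directed edge;
\item no member is a proper prefix of another, where pins count as letters;
\item those members that have a terminal pin all end with the same directed edge and pin;
\item $\crs(x,y)\le j$ for distinct $x,y\in F$.
\end{enumerate}

\begin{prop}\label{fan}
A $j$-fan has at most $(M+2)^{j+1}$ members.
\end{prop}

\begin{proof}
We use induction on $j$. For $j=-1$, condition (4) allows at most one member. Let $F$ be a non-empty $j$-fan with $j\ge0$.

Delete the common terminal pin, if there is one, from the disjoint union of the $M$ intervals $I_e$. Choose an interior point of each remaining component, and call these points \emph{gates}. There are at most $M+1$ gates. If members of $F$, read forwards, take two different exits at a directed edge, then a gate lies strictly between these exits.

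The prefixes of members of $F$ form a rooted tree, whose root is the common first edge with its initial pin. By (2), the leaves are the members of $F$. For a gate $c\in I_e$, let $F_c$ be the set of words $wc$ such that $w$ is a node ending with $e$ that has children $wa,wb$ with $a<c<b$. A node with $d\ge1$ children contributes to at least $d-1$ of the sets $F_c$. The sum of $d-1$ over these nodes is $|F|-1$, so
\[
|F|\le1+\sum_c|F_c| .
\]

We claim that each $F_c$ is a $(j-1)$-fan. Its members are simple by Lemma \ref{between}, and (1)--(3) are clear. Let $uc\neq vc$ be in $F_c$. The lifts $U,V$ of $u,v$ ending with $e$ are distinct and both have initial pins, so they split at the rear end of their common segment. Say $U<_-V$. Choose children $ub$ and $va'$ with $a'<c<b$. These are prefixes of members of $F$, so $\crs(ub,va')\le j$. Lemma \ref{drop} gives $\crs(uc,vc)\le j-1$, proving the claim.

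Hence $|F|\le1+(M+1)(M+2)^j\le(M+2)^{j+1}$.
\end{proof}

\section{Proof of Theorem \ref{A}}

A \emph{cycle} is a directed, cyclically reduced closed edge path in $G$ that is not a proper power, taken up to cyclic rotation. Its length is $|\gamma|$. An unpinned word \emph{occurs in} $\gamma$ if it is a subpath of the bi-infinite periodic path $\cdots\gamma\gamma\gamma\cdots$.

An essential simple closed curve on $S'$ gives two cycles, one for each direction. They are different, because no non-trivial element of a free group is conjugate to its inverse.

\begin{lem}\label{short}
Let $\gamma,\delta$ be cycles representing essential simple closed curves. Let $x$ occur in $\gamma$ and $y$ in $\delta$. If the two curves are the same, then $\crs(x,y)=0$. If they are different, $|x|\le|\gamma|+1$ and $|y|\le|\delta|+1$, then $\crs(x,y)\le\iota(\gamma,\delta)$.
\end{lem}

\begin{proof}
Lift $x,y$ to segments $X\subset A$ and $Y\subset B$ of the axes in $T$ of elements $\gamma,\delta\in\pi$ representing the cycles. If $X$ crosses $hY$, then the ends of $A$ and $hB$ are linked at infinity. Two lifts of one simple curve are never linked, which proves the first statement.

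For different curves, $\iota(\gamma,\delta)$ is the number of double cosets $\langle\gamma\rangle h\langle\delta\rangle$ for which $A$ and $hB$ are linked. So it suffices to show that each double coset contributes at most once to $\crs(x,y)$. Suppose that $X$ crosses both $hY$ and $h'Y$, where $h'=\gamma^rh\delta^s$. The common segments are $\sigma=A\cap hB$ and $A\cap h'B=\gamma^r\sigma$. Both lie in $X$ with its first and last edges removed, which has fewer than $|\gamma|$ edges. Hence $r=0$. In the same way, $h^{-1}\sigma$ and $\delta^{-s}h^{-1}\sigma$ lie in $Y$ with its first and last edges removed, so $s=0$.
\end{proof}

Let $\Lambda$ be a finite set of cycles. A \emph{fork} of $\Lambda$ is an unpinned word $w$ such that, for each of the two edges $b$ that can follow $w$, the word $wb$ occurs in some member of $\Lambda$ of length at least $|w|$. There are finitely many forks. A fork is \emph{maximal} if it is not a proper suffix of another fork.

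\begin{lem}\label{forks}
Suppose that
\begin{itemize}
\item[$(*)$] for each $\gamma\in\Lambda$, some word of length $|\gamma|+1$ occurs in $\gamma$ and in no longer member of $\Lambda$.
\end{itemize}
If $\Lambda$ has $\Phi$ maximal forks, then $|\Lambda|\le M+2\Phi$.
\end{lem}

\begin{proof}
Fix $\gamma\in\Lambda$. Call a word $x$ occurring in $\gamma$ \emph{private} if it occurs in no $\delta\in\Lambda\setminus\{\gamma\}$ with $|\delta|\ge|x|$. Let $\ell+1$ be the least length of a private word. By $(*)$, $\ell\le|\gamma|$. If $\ell=0$, then $\gamma$ uses a directed edge that no other member uses. There are at most $M$ such $\gamma$, so assume that $\ell\ge1$.

By minimality, each word $w$ of length $\ell$ occurring in $\gamma$ also occurs in some $\delta\in\Lambda\setminus\{\gamma\}$ with $|\delta|\ge \ell$. Call any such $\delta$ a \emph{witness} for $w$.

\smallskip
\emph{Claim: there is a private word $wb$ of length $\ell+1$ such that $w$ is a fork.}

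Suppose not, and consider an occurrence in $\gamma$ of a private word $wb$ of length $\ell+1$. Let $\delta$ be any witness for $w$. Since $w$ is not a fork and $|\gamma|\ge\ell$, the word $w$ is followed by $b$ in $\delta$. Since $wb$ is private, this forces $|\delta|=\ell$. There are two consequences. First, the first and last edges of $wb$ coincide. Second, the word $aw$ of length $\ell+1$ that starts one step earlier in $\gamma$ is also private, since otherwise $w$ would have a witness of length at least $\ell+1$.

Repeating the argument backwards around $\gamma$ shows that $\gamma$ has period $\ell$. As $\gamma$ is not a proper power and $\ell\le|\gamma|$, we get $|\gamma|=\ell$. Then $\gamma$ and $\delta$ are both the cycle obtained by closing up $w$. This contradiction proves the claim.

\smallskip
Take $wb$ as in the claim, and let $z$ be a maximal fork with suffix $w$. Then $zb$ occurs in $\gamma$. This is clear if $z=w$. Otherwise $zb$ occurs in a member of length at least $|z|\ge\ell+1$, and this member is $\gamma$ because $wb$ is private.

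Any other member $\delta$ in which $zb$ occurs has $|\delta|\le\ell\le|\gamma|$. Equality throughout would again make both cycles the closure of $w$. So $\gamma$ is the unique longest member in which $zb$ occurs. Thus $(z,b)$ determines $\gamma$, and there are $2\Phi$ such pairs.
\end{proof}

\begin{prop}\label{class}
Let $\Gamma'$ be a finite $k$-system on $S'$, and let $\Lambda$ be its set of $2|\Gamma'|$ cycles. If $\Lambda$ satisfies $(*)$, then $|\Gamma'|\le M/2+M(M+2)^k$.
\end{prop}

\begin{proof}
Fix a directed edge $e$, and let $a=-1$, $c=0$, $b=1$ in $I_e$. Let $u$ be a maximal fork ending with $e$. The words $ua,ub$ are simple by Lemma \ref{short}, so $uc$ is simple by Lemma \ref{between}.

Let $v$ be another maximal fork ending with $e$. Neither of $u,v$ is a suffix of the other, so their lifts ending with $e$ split at the rear end; say $U<_-V$. By Lemma \ref{short} and the definition of a fork, $\crs(ub,va)\le k$. By Lemma \ref{drop}, $\crs(uc,vc)\le k-1$.

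Hence the reverses of the words $uc$ form a $(k-1)$-fan. By Proposition \ref{fan}, at most $(M+2)^k$ maximal forks end with $e$. So $\Phi\le M(M+2)^k$, and Lemma \ref{forks} finishes the proof.
\end{proof}

It remains to choose a triangulation for which a given system splits into $k$ parts that satisfy $(*)$.

\begin{proof}[Proof of Theorem \ref{A}]
It suffices to bound a finite $k$-system $\Gamma$ on $S$. Realize it by geodesics. Let $C\subset\Gamma$ be a maximal set of pairwise disjoint curves. Since $|C|\le3|\chi|$, we may assume that $\Gamma\ne C$. Let $D\subset C$ be a minimal subset such that every curve of $\Gamma\setminus C$ meets a curve of $D$.

On each $d\in D$, remove one point that lies on no other curve of $\Gamma$. Call the resulting surface $S'$. Then $\Gamma\setminus C$ is a $k$-system on $S'$. The curves of $D$ become disjoint, non-isotopic, essential arcs, and we extend these to an ideal triangulation of $S'$. The dual graph $G$ has
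\[
M=6(|\chi|+|D|)
\]
directed edges.

For $\gamma\in\Gamma\setminus C$ and $d\in D$, let $m_d(\gamma)$ be the number of times a cycle of $\gamma$ traverses the edge dual to $d$, in either direction. Cancelling backtracks cannot increase this count, so $m_d(\gamma)\le|\gamma\cap d|\le k$. If $m_d(\gamma)=0$, then $\gamma$ can be homotoped off $d$ in $S$, so the geodesics $\gamma$ and $d$ are disjoint. Therefore $\Gamma\setminus C$ is the union of the $k$ sets
\[
\Gamma_m=\{\gamma\in\Gamma\setminus C:\ \max_{d\in D}m_d(\gamma)=m\},\qquad 1\le m\le k .
\]

The cycles of each $\Gamma_m$ satisfy $(*)$. Indeed, given such a cycle $\gamma$, choose $d$ with $m_d(\gamma)=m$. Take a word of length $|\gamma|+1$ in $\gamma$ that starts, and hence ends, with the edge dual to $d$. It traverses this edge $m+1$ times. If it occurs in a longer cycle $\delta$, then it fits within one period of $\delta$. So $m_d(\delta)\ge m+1$, and $\delta$ does not come from $\Gamma_m$.

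Proposition \ref{class} and $|C|\le M/2$ now give
\[
|\Gamma|\le \frac M2+k\Big(\frac M2+M(M+2)^k\Big)\le k(M+2)^{k+1}.
\]
In general $|D|\le3|\chi|$, so $M\le24|\chi|$. If $S$ is orientable, then $|D|\le\frac32|\chi|$, so $M\le15|\chi|$.

Finally, let $S=S_{g,n}$ and $k=1$. By minimality of $D$, for each $d\in D$ some curve meets $d$ exactly once and misses the rest of $D$. So the disjoint curves of $D$ are linearly independent in $H_1(S_g;\Z/2)$. Hence $|D|\le g\le|\chi|/2+1$ and $M+2\le9|\chi|+8$.
\end{proof}

\section{Trading punctures for crosscaps}

Fix $g\ge0$ and $k\ge1$, and put
\[
(K,\kappa)=(k+1,\,1)\ \text{ if $k$ is even},\qquad (K,\kappa)=(k,\,2g+1)\ \text{ if $k$ is odd}.
\]
For $n\ge3$ and $0\le j\le K$, let $\Sigma_{j,n}$ be obtained from $S_{g,n}$ by replacing $j$ discs with M\"obius bands, whose cores we call $E_1,\dots,E_j$.

Call a simple closed curve on $\Sigma_{j,n}$ \emph{admissible} if it is not null-homotopic and has odd intersection number with each $E_i$. For $j=0$ this includes the $n$ curves around the punctures. For $j\ge1$, admissible curves are non-separating and hence essential. An admissible curve is one-sided exactly when $j$ is odd.

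Let $f(j,n)$ be the largest number of pairwise non-isotopic admissible curves on $\Sigma_{j,n}$ with pairwise intersection numbers at most $k-j$. It is finite by Theorem \ref{A}.

\begin{lem}\label{top}
$f(K,n)\le\kappa$.
\end{lem}

\begin{proof}
For even $k$, the condition $\iota\le-1$ allows at most one curve. For odd $k$ we use a parity argument, as in \cite{MRT}. Take $m$ disjoint admissible curves on $\Sigma_{k,n}$ and fill in the punctures. Their mod $2$ homology classes have the form $v_i+[E_1]+\dots+[E_k]$ with $v_i\in H_1(S_g;\Z/2)$. Since the curves are disjoint and $k$ is odd, $v_i\cdot v_l=1$ for $i\ne l$. Also $v_i\cdot v_i=0$. This Gram matrix is the identity plus a matrix of rank one, so $m-1\le2g$.
\end{proof}

\begin{prop}\label{rec}
For $n\ge4$ and $0\le j<K$,
\[
f(j,n)\le f(j,n-1)+f(j+1,n-1)+\mathbf 1_{j=0}.
\]
\end{prop}

We prove this in the rest of the section. Write $\Sigma=\Sigma_{j,n-1}$ and $\Sigma^\circ=\Sigma\setminus\{p\}=\Sigma_{j,n}$. Put $\ell=k-j$, and let $\varepsilon\in\{0,1\}$ be the parity of $j$. Since $j<K$, we have $\varepsilon\le\ell$.

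Define a graph $\cG$. Its vertices are the isotopy classes of admissible curves on $\Sigma^\circ$ that are not null-homotopic in $\Sigma$. The last condition excludes only the curve around $p$, which is admissible only when $j=0$. Two distinct vertices are adjacent if they are the two \emph{push-offs} of a simple closed curve $a\subset\Sigma$ through $p$, that is, the curves obtained by moving $a$ slightly to either side of $p$.

Equal or adjacent vertices have intersection number $\varepsilon$. Two vertices lie in the same component of $\cG$ exactly when they are isotopic in $\Sigma$, since a generic isotopy passes through $p$ finitely many times.

\begin{lem}\label{convex}
Let $\alpha',\alpha,\alpha'',\delta$ be distinct vertices, with $\alpha'$ and $\alpha''$ adjacent to $\alpha$. If $\iota(\alpha',\delta)<\iota(\alpha,\delta)$, then $\iota(\alpha,\delta)<\iota(\alpha'',\delta)$.
\end{lem}

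\begin{proof}
Put the four curves in pairwise minimal position in $\Sigma^\circ$, without triple points. For example, slightly perturb their geodesics in a hyperbolic metric with funnel ends.

We first find a region $R'$ between $\alpha$ and $\alpha'$. If $\varepsilon=0$, the two curves are disjoint and homotopic in $\Sigma$, so they cobound an annulus $R'$ in $\Sigma$. If $\varepsilon=1$, they cross once. A regular neighbourhood $Z$ of their union is then a projective plane with two holes, and each circle of $\partial Z$ runs once along $\alpha$ and once along $\alpha'$. One of these circles bounds a disc in $\Sigma$. Otherwise $Z$ would be incompressible, and the one-sided curves $\alpha,\alpha'$, being homotopic in $\Sigma$, would be homotopic in $Z$; but they differ in $H_1(Z;\Z/2)$. So $\Sigma\setminus(\alpha\cup\alpha')$ has a disc component $R'$ whose two sides are $\alpha$ and $\alpha'$, cut at their crossing.

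In both cases $p\in R'$, because $\alpha$ and $\alpha'$ are not isotopic in $\Sigma^\circ$. Pushing $\alpha$ across $p$ along any embedded arc in $R'$ from $\alpha$ to $p$ gives a curve isotopic to $\alpha'$. Define $R''$ in the same way for $\alpha''$.

The curve $\delta$ meets $R'$ in disjoint arcs. An arc with both ends on $\alpha$, or both ends on $\alpha'$, cuts off a bigon. By minimal position this bigon contains $p$. Arcs of these two kinds cannot both occur, since their bigons would be disjoint. Counting endpoints gives
\[
\iota(\alpha,\delta)-\iota(\alpha',\delta)=2\,\#\{\text{arcs with both ends on }\alpha\}-2\,\#\{\text{arcs with both ends on }\alpha'\}.
\]
By hypothesis, then, some arc has both ends on $\alpha$. Taking an innermost one shows that the component $B$ of $\Sigma\setminus(\alpha\cup\delta)$ containing $p$ is a bigon inside $R'$.

Suppose that $\iota(\alpha'',\delta)\le\iota(\alpha,\delta)$. The same count in $R''$ shows that no arc of $\delta$ in $R''$ has both ends on $\alpha''$. So every component of $R''\setminus\delta$ abuts $\alpha$, and some embedded arc in $R''$ joins $\alpha$ to $p$ without meeting $\delta$. Its interior lies in $B\subset R'$. Pushing $\alpha$ along it gives a curve isotopic to both $\alpha'$ and $\alpha''$, a contradiction.
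\end{proof}

Let $\Gamma$ be a largest set of vertices of $\cG$ with pairwise intersection numbers at most $\ell$. Then $f(j,n)\le|\Gamma|+\mathbf 1_{j=0}$. Let $\cG[\Gamma]$ be the induced subgraph. In any graph, the number of vertices is at most the number of components plus the number of edges. So Proposition \ref{rec} follows from the next two lemmas.

\begin{lem}
$\cG[\Gamma]$ has at most $f(j,n-1)$ components.
\end{lem}

\begin{proof}
The members of $\Gamma$ represent at most $f(j,n-1)$ isotopy classes in $\Sigma$. So it suffices to show that no path of $\cG$ joins two different components of $\cG[\Gamma]$. Suppose that $\alpha_0,\dots,\alpha_r$ is a shortest such path. Then $r\ge2$, the $\alpha_t$ are distinct, and $\alpha_1,\dots,\alpha_{r-1}\notin\Gamma$.

Let $\delta\in\Gamma\setminus\{\alpha_0,\alpha_r\}$. By Lemma \ref{convex}, once the sequence $\iota(\alpha_t,\delta)$ increases, it keeps increasing. Hence
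\[
\iota(\alpha_1,\delta)\le\max\{\iota(\alpha_0,\delta),\iota(\alpha_r,\delta)\}\le\ell .
\]
For $\delta=\alpha_r$, the same argument on $\alpha_0,\dots,\alpha_{r-1}$ gives $\iota(\alpha_1,\alpha_r)\le\max\{\ell,\varepsilon\}=\ell$. Finally $\iota(\alpha_1,\alpha_0)=\varepsilon\le\ell$. So $\alpha_1$ can be added to $\Gamma$, a contradiction.
\end{proof}

\begin{lem}
$\cG[\Gamma]$ has at most $f(j+1,n-1)$ edges.
\end{lem}

\begin{proof}
For each edge choose a curve $a$ through $p$ whose push-offs are its endpoints, and view $a$ as a proper arc in $\Sigma^\circ$. The isotopy class of this arc determines the push-offs, so different edges give non-isotopic arcs.

Replace a small disc around $p$ by a M\"obius band with core $E$. This gives $\widehat\Sigma=\Sigma_{j+1,n-1}$, and we identify $\widehat\Sigma\setminus E$ with $\Sigma^\circ$. Close up $a$ by an embedded arc of the band that crosses $E$ once. Such an arc is unique up to isotopy once its endpoints are given. We obtain an admissible curve $\hat a$ on $\widehat\Sigma$, whose isotopy class depends only on that of the arc $a$.

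Conversely, $\hat a$ determines the arc $a$. To see this, note that $\hat a$ is not homotopic to $E$, because collapsing $E$ to $p$ sends $\hat a$ to a non-trivial curve of $\Sigma$. It meets $E$ once, so the two are in minimal position. A lift of $\hat a$ to the universal cover therefore crosses exactly those lifts of $E$ that separate its ends, once each. Two consecutive ones determine the proper homotopy class of $a$ in $\widehat\Sigma\setminus E$. So different edges give non-isotopic curves $\hat a$.

It remains to show that $\iota(\hat a,\hat b)\le\ell-1$ when $a,b$ come from different edges. Put the arcs in minimal position, with $t$ crossings away from $p$. Then no component of $\Sigma\setminus(a\cup b)$ is a disc bounded by just one side on $a$ and one side on $b$. Indeed, such a disc would let us reduce $t$ if at most one of its corners were at $p$, and would make the arcs isotopic if both were. Nor is any component a disc bounded by $a$ alone or by $b$ alone, since both curves are non-trivial in $\Sigma$.

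\emph{Case 1: the ends of $a$ and $b$ alternate around $p$.} The closing arcs in the M\"obius band can be chosen disjoint, so $\iota(\hat a,\hat b)\le t$. Moving $a\cup b$ slightly off $p$ gives push-offs $\alpha,\beta$ with $t+1$ crossings. They form no bigon, by the previous paragraph. So $\iota(\alpha,\beta)=t+1$.

\emph{Case 2: the ends do not alternate.} The closing arcs can be chosen to cross once, so $\iota(\hat a,\hat b)\le t+1$. Now $a$ and $b$ touch at $p$. Push them through each other there, obtaining push-offs $\alpha,\beta$ with $t+2$ crossings and a small bigon containing $p$. The other complementary regions correspond to those of $a\cup b$. A sector at $p$ between $a$ and $b$ becomes one corner, and a sector between the two ends of the same arc becomes two corners. Any further bigon would therefore come from one of the discs excluded above. So there is no bigon in $\Sigma^\circ$, and $\iota(\alpha,\beta)=t+2$.

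In both cases $\iota(\hat a,\hat b)\le\iota(\alpha,\beta)-1$ with $\alpha,\beta\in\Gamma$. Finally $\iota(\alpha,\beta)\le\ell$. This holds even if $\alpha$ and $\beta$ are the same vertex, because $\varepsilon\le\ell$.
\end{proof}

\section{Proof of Theorem \ref{B}}

The lower bounds refine Greene's construction \cite[\S2]{G2}, which combines those of \cite{MRT} and \cite{P}. We use graphs of polynomials, as Bar-Natan \cite{B} does for $2$-systems of arcs.

\begin{lem}\label{lower}
Let $m\ge3$, $h\ge0$ and $k\ge1$. Then $N_k(S_{h,m})\ge\binom{m-1}{k+1}$ if $k$ is even, and $N_k(S_{h,m})\ge(2h+1)\binom{m-1}{k}-2$ if $k$ is odd.
\end{lem}

\begin{proof}
Let $K$ be the odd member of $\{k,k+1\}$, as before. We may assume that $m>K$. For each $K$-element set $A\subset\{\frac32,\frac52,\dots,m-\frac12\}$, put $P_A(x)=\prod_{a\in A}(x-a)$. Consider the graphs of $qP_A$, for $q=1,\dots,2h+1$, in a sufficiently tall rectangle $Q$ over $[-L,L]$. Puncture $Q$ at $(1,0),\dots,(m,0)$; the graphs avoid these points.

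For large $L$, the endpoints of the graphs are distinct. The right endpoints lie in disjoint intervals $J_q^+$, one for each $q$, whose heights increase with $q$. Since $K$ is odd, the left endpoints lie in disjoint intervals $J_q^-$ whose heights decrease with $q$. Join $J_q^+$ to $J_q^-$ by a band that forms an annulus with the rectangle. Close up each graph by a straight segment in its band, obtaining simple closed curves $\gamma_{q,A}$.

The resulting surface is orientable, and the cores of the $2h+1$ annuli pairwise cross once. Its mod $2$ intersection form therefore has rank $2h$, and capping off the boundary gives $S_{h,m}$.

Curves with different $q$ meet only in $Q$. Their intersection number is odd and at most $K$, so in particular they are not isotopic.

Two curves $\gamma_{q,A}\neq\gamma_{q,B}$ have at most $K-1$ common points in $Q$ and at most one in the band. They lie in a planar subsurface, so their intersection number is even, and hence at most $K-1$. Their mod $2$ homology classes differ by the sum of the loops around those punctures at which $P_A$ and $P_B$ have different signs. This set of punctures is non-empty and omits $(m,0)$, so the sum is non-zero and the curves are not isotopic.

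If $h\ge1$, all the curves are non-separating. If $h=0$, each curve separates the punctures according to the sign of $P_A$, leaving at least $(K+1)/2$ on each side. So all the curves are essential, with two exceptions when $h=0$ and $K=1$. For odd $k$, take all the essential curves. For even $k$, take those with $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The first assertion says that
\begin{equation}\label{asym}
N_k(S_{g,n})=\kappa\binom nK+O_k\big((g+1)^{k+2-K}(g+n)^{K-1}\big).
\end{equation}
For $n\le2$ this follows from Theorem \ref{A}, so let $n=r+3$ with $r\ge0$. By Lemma \ref{top}, Proposition \ref{rec} and Pascal's rule, induction on $r$ gives
\[
f(j,r+3)\le\kappa\binom r{K-j}+\sum_{i=j}^{K-1}\binom r{i-j}f(i,3)+r\,\mathbf 1_{j=0}\qquad(0\le j\le K).
\]
The surface $\Sigma_{i,3}$ has $|\chi|=2g+1+i$ and carries at most three inessential admissible curves. So $f(i,3)=O_k((g+1)^{k+1-i})$, by Theorem \ref{A} when $i<k$ and by the bound on $N_0$ when $i=k$. The $n$ curves around the punctures can be added to any $k$-system on $S_{g,n}$ without creating intersections. Therefore
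\[
N_k(S_{g,n})\le f(0,n)-n\le\kappa\binom nK+O_k\Big(\sum_{i=0}^{K-1}n^i(g+1)^{k+1-i}\Big).
\]
This is the upper bound in \eqref{asym}. The lower bound is Lemma \ref{lower} with $(h,m)=(g,n)$, since $\binom nK-\binom{n-1}K\le n^{K-1}$.

We have $|\chi|/2\le g+n\le3|\chi|$, so \eqref{asym} gives the upper bounds in the second assertion. For the lower bounds, put $h=\lfloor g/2\rfloor$ and $m=n+g-h$. Then $2h+1\ge(g+1)/2$ and $m\ge(g+n)/2$. Replacing neighbourhoods of $g-h$ punctures of $S_{h,m}$ by one-holed tori gives $S_{g,n}$, and non-isotopic essential curves stay non-isotopic and essential. So $N_k(S_{g,n})\ge N_k(S_{h,m})$, and Lemma \ref{lower} gives the required order once $g+n$ is large in terms of $k$. Each of the finitely many remaining surfaces other than $S_{0,3}$ has $N_k\ge1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABG} T.~Aougab, I.~Biringer and J.~Gaster, \emph{Packing curves on surfaces with few intersections}, arXiv:1610.06514.

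\bibitem{AG} T.~Aougab and J.~Gaster, \emph{From arcs to curves: quadratic growth of 1-systems}, arXiv:2508.05555.

\bibitem{B} A.~Bar-Natan, \emph{Arcs on punctured disks intersecting at most twice with endpoints on the boundary}, arXiv:1708.06402.

\bibitem{C} J.~Cassaigne, \emph{Complexit\'e et facteurs sp\'eciaux}, Bull. Belg. Math. Soc. Simon Stevin \textbf{4} (1997), 67--88.

\bibitem{E} D.~B.~A.~Epstein, \emph{Curves on 2-manifolds and isotopies}, Acta Math. \textbf{115} (1966), 83--107.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{G1} J.~E.~Greene, \emph{On curves intersecting at most once}, arXiv:1807.05658.

\bibitem{G2} J.~E.~Greene, \emph{On curves intersecting at most once, II}, arXiv:1811.01413.

\bibitem{HS} J.~Hass and P.~Scott, \emph{Intersections of curves on surfaces}, Israel J. Math. \textbf{51} (1985), 90--120.

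\bibitem{JMM} M.~Juvan, A.~Malni\v c and B.~Mohar, \emph{Systems of curves on surfaces}, J. Combin. Theory Ser. B \textbf{68} (1996), 7--22.

\bibitem{KLS} A.~Kent, C.~Leininger and S.~Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. \textbf{637} (2009), 1--21.

\bibitem{MRT} J.~Malestein, I.~Rivin and L.~Theran, \emph{Topological designs}, Geom. Dedicata \textbf{168} (2014), 221--233.

\bibitem{P} P.~Przytycki, \emph{Arcs intersecting at most once}, Geom. Funct. Anal. \textbf{25} (2015), 658--670.

\end{thebibliography}

\end{document}
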